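\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Mc}{\mathcal M}
\newcommand{\E}{\mathbb E}
\newcommand{\bn}{\mathbf n}
\newcommand{\bp}{\mathbf p}
\newcommand{\bc}{\mathbf c}
\newcommand{\bq}{\mathbf q}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\rad}{\operatorname{rad}}

\title[The Riemann hypothesis near Beurling's threshold]{Failure of the Riemann Hypothesis near Beurling's Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11N80; Secondary 11M26, 11K38}
\keywords{Beurling generalized primes, Beurling's conjecture, zero-free regions, martingales, wavelets}

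\begin{document}
\begin{abstract}
Beurling conjectured that the relation $N(x)=x+o(\log x)$ characterizes the ordinary primes among generalized prime systems. Pavlenkov's recent counterexample, like Olofsson's examples with error $O(\log x)$, changes very few primes and preserves the zeros of the Riemann zeta function. We show that the logarithmic order can be reached, up to a power of $\log\log x$, with no arithmetic structure. We construct algebraically independent generalized primes for which $N(x)=x+O(\log x\,(\log\log x)^{140})$ and whose zeta function has zeros with real parts tending to $1$. The primes are chosen at random, with a density that anticipates and cancels the irregularities of the composite numbers.
\end{abstract}
\maketitle

\section{Introduction}

A system of Beurling generalized primes is an unbounded sequence $\Pc$ of real numbers $1<p_1<p_2<\cdots$. Let $\Nc$ be the semigroup of their formal products, let $N_{\Pc}(x)$ count the elements of $\Nc$ not exceeding $x$, and put $\zeta_{\Pc}(s)=\sum_{n\in\Nc}n^{-s}$.

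Beurling asked how closely such a system can imitate the ordinary integers. He conjectured (see \cite[p.~103, (12)]{Erdos}) that
\begin{equation}\label{eq:conj}
 N_{\Pc}(x)=x+o(\log x)
\end{equation}
holds only for the ordinary primes. Olofsson \cite{Olofsson} found other systems with error $O(\log x)$, and Pavlenkov \cite{Pavlenkov} disproved the conjecture by attaining the error $O((\log x)^{0.993})$. These systems retain all but a very thin set of ordinary primes, and in $\Re s>0$ their zeta functions have the same zeros as Riemann's. They leave open whether an error of roughly logarithmic size forces any arithmetic structure, or any form of the Riemann hypothesis.

The known systems violating the Riemann hypothesis have much larger errors. Diamond, Montgomery and Vorhauer \cite{DMV} obtained zeros tending to the line $\Re s=1$ with $N_{\Pc}(x)=ax+O(x^\theta)$ for any $\theta>1/2$; see also \cite{Zhang,BV}. Their method approximates a prescribed density of primes by a random sequence, and it stops at $\theta=1/2$ (compare \cite{Hilberdink} and \cite[Section~1]{BDR}). Assuming the classical Riemann hypothesis, Broucke, Debruyne and R\'ev\'esz \cite{BDR} reached every $\theta>2/5$, with zeros in $1/2<\Re s<2/3$, by modifying the ordinary primes. We replace these powers of $x$ by $(\log x)^{1+o(1)}$, unconditionally.

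\begin{theorem}\label{thm:main}
There is a system $\Pc$ of algebraically independent generalized primes such that
\begin{equation}\label{eq:main}
 N_{\Pc}(x)=x+O\big(\log x\,(\log\log x)^{140}\big),\qquad x\to\infty,
\end{equation}
and such that, for some constant $D$, the function $\zeta_{\Pc}$ has zeros $\beta+i\gamma$ with $\gamma$ arbitrarily large and
\begin{equation}\label{eq:zeros}
 \beta\geq1-D\,\frac{\log\log\gamma}{\log\gamma}.
\end{equation}
Moreover, $p_{i+1}-p_i\leq(2+o(1))\log p_i$.
\end{theorem}

Thus the estimate $N_{\Pc}(x)=x+O((\log x)^{1+\varepsilon})$ implies neither a power saving in the prime number theorem nor the Vinogradov--Korobov zero-free region. We do not reach $O(\log x)$, and we do not decide the revised conjecture proposed in \cite{Pavlenkov}.

The construction has two parts. Put $\ell=\log x$ and ignore powers of $\log\ell$. First, the density of the primes near $x$ is chosen to complement the density of the composite numbers, averaged over intervals of length $\ell^2$. This is possible only if the composite numbers have fluctuations $O(\ell)$ in every such interval. For random primes this is the typical size, but the largest fluctuations are of order $\ell^{3/2}$. The second part removes them in advance. A fluctuation of probability much less than $e^{-L}$ is already visible when the primes up to $xe^{-2L}$ have been chosen. It is then cancelled by changing the density of the primes near the points $x/m$, $m\leq e^L$, almost all of which are not needed for any other rare event. The use of the sparseness of bad events is modelled on Beck's approach to the local lemma \cite{Beck}.

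Section~2 describes the random system, and Section~3 bounds the number of its integers in short intervals. In Section~4 we show that large fluctuations are sparse, and in Section~5 we cancel them. The theorem is proved in Section~6, and Section~7 states what remains open.

Unless stated otherwise, implied constants and the positive constants $c,C$ are absolute. In particular they do not depend on the large parameter $j_0$ introduced below. The letters $d,m,n$ denote elements of $\Nc$, and $p$ an element of $\Pc$. Divisibility and the functions $\Omega$, $\mu$, $\rad$, $P^+$, $P^-$ refer to factorization in $\Nc$.

\section{The random construction}

We work in the variable $v=\log x$, with the measures
\[
 \bn=\sum_n\frac{\delta_{\log n}}n,\quad
 \bp=\sum_p\frac{\delta_{\log p}}p,\quad
 \bq=\sum_{k\geq2}\sum_p\frac{\delta_{k\log p}}{kp^k},\quad
 \bc=\bn-\delta_0-\bp .
\]
Thus $\bn$ is the convolution exponential of $\bp+\bq$, and $\bc$ represents the composite numbers. We write $\bn(f)=\int f\,d\bn$ and identify a function $F$ with the measure $F\,dv$.

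Put $v_0=10^4$ and $v_1=e^{\gamma_0}v_0^2$, where $\gamma_0$ is Euler's constant. Let $\lambda_0(v)$ equal $0$ for $v<v_0$, $2/v$ on $[v_0,v_1]$, and $1/v$ for $v>v_1$. Then $\zeta_0(s)=\exp\int e^{(1-s)v}\lambda_0(v)\,dv$ continues analytically apart from a simple pole at $s=1$ with residue $1$. It is bounded away from this pole in $\Re s\geq1/2$.

An \emph{intensity} is a random function $\lambda$ on $[v_0,\infty)$ such that $\lambda(v)$ is determined by the primes up to $e^{v-1}$ and
\begin{equation}\label{eq:window}
 |\lambda(v)-\lambda_0(v)|\leq\frac1{v\log^2v}.
\end{equation}
Put $s_0=v_0$, define $s_i$ by $\int_{s_{i-1}}^{s_i}\lambda e^v\,dv=1$, and choose $\log p_i\in(s_{i-1},s_i)$ with conditional density $\lambda e^v$. For deterministic $\lambda$ this is the sampling procedure of \cite{BV}. We write $\E_{i-1}$ for expectation given $p_1,\ldots,p_{i-1}$. The primes are almost surely algebraically independent, they satisfy the last assertion of Theorem~\ref{thm:main}, and
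\begin{equation}\label{eq:sampling}
 \Big|\int_0^ue^v\,d\be\Big|\leq1,\qquad\text{where }\be=\bp-\lambda .
\end{equation}
Hence the Chebyshev and Mertens estimates hold for every outcome. The usual elementary arguments give
\begin{equation}\label{eq:mertens}
\begin{gathered}
 N_{\Pc}(x)\ll x,\qquad \sum_{P^+(n)\leq y}\frac1n\ll\log y,\qquad
 \sum_{P^+(n)\leq y}\frac{8^{\Omega(n)}}{n^{1-1/\log y}}\ll(\log y)^8,\\
 \sum_{1<n\leq x,\ P^-(n)>y}\frac1n\gg\frac{\log x}{\log y}\qquad(x\geq y^C).
\end{gathered}
\end{equation}

We call a function \emph{smooth} if $|f^{(k)}|\leq C^{k+1}k!^2$ for all $k$. The Fourier transform of a smooth function of compact support is $O(\exp(-c|t|^{1/2}))$. Fix a smooth nonincreasing $\chi$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Then $\xi(v)=-\chi'(v-1)$ is a probability density on $[0,1]$. The initial part of the system is governed by
\[
 \lambda_1(v)=\lambda_0(v)-\sum_i\varepsilon_i\,\xi(v-s_i-2),\qquad
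 \varepsilon_i=-\log(1-p_i^{-1})-\E_{i-1}p_i^{-1}.
\]
Since $\varepsilon_i\ll p_i^{-2}\log p_i$, we have $\lambda_1-\lambda_0\ll e^{-v}$, and $\lambda_1$ satisfies \eqref{eq:window}.

\begin{lemma}\label{lem:free}
If $\lambda=\lambda_1$, then $\sup_{x\geq1}x^{-2/3}|N_{\Pc}(x)-x|<\infty$ almost surely.
\end{lemma}

\begin{proof}
For $s=\sigma+it$ with $3/5\leq\sigma\leq2$,
\[
 \log\frac{\zeta_{\Pc}(s)}{\zeta_0(s)}
 =\sum_i\big(-\log(1-p_i^{-s})-\E_{i-1}p_i^{-s}\big)+\int e^{(1-s)v}(\lambda_1-\lambda_0)\,dv .
\]
This vanishes at $s=1$. Up to $O(1)$ it is the sum of the martingale differences $p_i^{-s}-\E_{i-1}p_i^{-s}\ll p_i^{-\sigma}\min(1,|s|p_i^{-1}\log p_i)$. Azuma's inequality on a net of spacing $|t|^{-2}$ and the Borel--Cantelli lemma bound the sum almost surely by $O(\sqrt{\log|t|})$ as $|t|\to\infty$. Thus $\zeta_{\Pc}$ has residue $1$ and grows like $|t|^{o(1)}$. Perron's formula with a smooth cutoff of relative width $x^{-2/5}$ proves the lemma.
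\end{proof}

By \cite{DH} there is a real function $\psi$ with spectrum in $2\leq|t|\leq9$ and $\psi(v)\ll\exp(-|v|^{1/2})$ such that the functions $2^{j/2}\psi(2^jv-k)$ form an orthonormal basis of $L^2(\mathbb R)$. Fix also real even functions $\varphi,\kappa$ with smooth Fourier transforms, where $\widehat\varphi=1$ on $[-2,2]$ and vanishes outside $[-4,4]$, and $\widehat\kappa=1$ for $2\leq|t|\leq8$ and vanishes outside $3/2\leq|t|\leq9$. Put $\psi_j(v)=2^j\psi(2^jv)\chi(2|v|-2)$, and define $\varphi_j,\kappa_j$ in the same way. These functions are supported in $[-1,1]$. Let $\Delta_j=\varphi_{j+1}-\varphi_j$.

Fix a large integer $j_0$. For $J\geq j_0$ put
\[
 H_J=\max\{J^2(\log J)^{140},\,2^{j_0-J/2}\},\qquad U_J=\log(2^JH_J),
\]
so that $0.3\leq U_{J+1}-U_J\leq0.7$. The functions $\chi_*(v)=\chi(v-U_{j_0})$ and $\chi_J(v)=\chi(v-U_{J+1})-\chi(v-U_J)$ form a partition of unity. With $\gamma_k=e^k/k^3$, define
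\[
 \lambda^\circ=\chi_*\lambda_1+\sum_{J\geq j_0}\chi_J\,(1-\varphi_J*\bc),\qquad
 \varpi(v)=8\sum_{k\geq3j_0}k^{-3}\xi(v-k)\cos(\gamma_kv).
\]
The term $\varpi$ will produce the zeros. In Section~5 we define a correction $b$, which vanishes on $[0,U_{j_0}]$. Our intensity is
\[
 \lambda=\lambda^\circ+\varpi+b
\]
wherever this expression satisfies \eqref{eq:window}, and $\lambda=\lambda_0$ elsewhere. Note that the composite numbers up to $e^{v+1}$ are determined by the primes up to $e^{v+1-v_0}$. We call the system \emph{regular up to $u$} if the first alternative holds on $[v_0,u]$. In that case, on $[0,u]$,
\begin{equation}\label{eq:identity}
 \bn-1=\chi_*(\delta_0+\bc+\lambda_1-1)+\sum_J\chi_J(\bc-\varphi_J*\bc)+\varpi+b+\be .
\end{equation}

\section{Estimates for short intervals}

The two lemmas of this section hold for every intensity.

\begin{lemma}\label{lem:pairs}
With probability at least $9/10$, for all $x\geq2$ and $0<\delta\leq1/2$,
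\[
 \sum_{\substack{n,n'\leq e^x,\ n\ne n'\\|\log(n/n')|\leq\delta}}\frac1n\ll\delta e^x\big(x+\log(1/\delta)\big)^6 .
\]
In particular, $|\log(n/n')|\geq e^{-3x}$ for distinct $n,n'\leq e^x$ when $x$ is large.
\end{lemma}

\begin{proof}
Up to order, such a pair is $(dp^kn_1,dn_2)$, where $k\geq1$ and $n_1,n_2$ consist of primes smaller than $p$. For given $k,n_1,n_2$, the conditional probabilities that $p_i$ can serve as $p$ have sum $O(\delta n_2/n_1)$. By \eqref{eq:mertens} the sum in the lemma has expectation $O(\delta e^xx^3)$. Apply Markov's inequality for integer values of $x$ and $\log(1/\delta)$.
\end{proof}

\begin{lemma}\label{lem:cluster}
Outside a further event of probability $1/10$ the following holds. If $x$ is large, $1\leq\theta\leq x$ and $k\geq0$, then every interval in $[1,e^x]$ of length $4^ke^{-\theta}x^{-C}$ contains $O(x/\theta)$ integers $n$ with $\Omega(n)\geq k$.
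\end{lemma}

\begin{proof}
Put $\eta=1/200$. Since $\Omega(n)\leq(\log n)/v_0$, it suffices to show that the set
\[
 A=\{n:v\leq\log n\leq v+e^{-X},\ \Omega(n)\geq k\}
\]
has $O(X/\theta)$ elements. Here $X\geq\theta$ are integers, $X$ is large, $v\in e^{-X}\mathbb Z$, $v\leq(1+\eta/10)X$ and $e^{v-X}8^{-k}\leq e^{-\theta}X^{-C/2}$. For each $X$ there are at most $e^{2X}$ cases.

Consider a model system with $2M_a$ formal primes of value $e^a$ for each integer $a\geq v_0$, where $M_a=\lceil10e^a/a\rceil$. The number of primes with $\log p\in[a,a+1)$, and the density $\lambda e^v$ there, are at most $M_a$. By successive conditioning, the correlation functions of the points $\log p$ are bounded by products of the numbers $M_a$. Moreover, confining $r$ independent integral linear forms to intervals of length $e^{-X}$ leaves a part of a unit cube of volume at most $e^{-rX}$. Thus the expected number of multiplicatively independent $r$-tuples in $A$ with any given pattern of exponents and of values $\lfloor\log p\rfloor$ is at most $e^{-rX}$ times the number of model tuples with that pattern.

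There are at most $e^v8^{-k}X^{O(1)}$ model integers up to $e^{v+1}$ with $\Omega\geq k$. For $C$ large, the probability that $A$ has multiplicative rank at least $3X/\theta$ is therefore at most $e^{-3X}$.

Next, let $n^*$ be the product of the distinct prime factors of a model integer $n$ lying outside a given set of $O(X^2)$ primes. Rankin's method gives $\sum_{n\leq e^{v+1}}(n^*)^{-1/3}\leq\exp(2v/3+O(X^{2/3}))$. Apply this to the members of a tuple in succession. For $\eta'\in\{\eta,1/4\}$ and $r\leq3X$, it shows that the expected number of independent $r$-tuples in $A$ with
\begin{equation}\label{eq:rad}
 \log\rad(n_1\cdots n_r)\leq(1-\eta')rX
\end{equation}
is at most $e^{-r\eta'X/4}$. We may thus assume, in all cases simultaneously, that $A$ has rank less than $3X/\theta$ and that \eqref{eq:rad} forces $r<12/\eta'$ for independent tuples.

It remains to compare $|A|$ with its rank. A subset of $A$ of bounded rank has bounded size. Indeed, in the norm $\|m/d\|=\log(md)$ on reduced fractions its elements have norm at most $2X$, and by Lemma~\ref{lem:pairs} their mutual distances are at least $X/4$. By \eqref{eq:rad} it follows that only $O(1)$ elements of $A$ have $\log\rad n\leq3X/4$. It follows likewise that for each $n\in A$ only $O(1)$ elements $n'\in A$ have $\log\rad\gcd(n,n')\geq3\eta X$. Hence there is a set $A'\subset A$ with $|A|\ll1+|A'|$ in which neither situation occurs.

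Suppose that $A'$ contains a minimal dependent set, of size $r+1$. Every prime dividing one of its members divides at least two. So $3X/4\leq3\eta Xr$, that is, $r\geq50$, and the logarithm of the radical of the product is at most $(r+1)(v+1)/2\leq3rX/4$. Omitting one member, we contradict \eqref{eq:rad} with $\eta'=1/4$. Thus $A'$ is independent, and $|A|\ll X/\theta$.
\end{proof}

From now on we work on the event that both lemmas hold. In particular, a unit interval in $[1,e^x]$ contains $O(x^{C+1})$ integers.

\section{An estimate for exceptional wavelets}

With an integer $j$, called the \emph{order}, we associate
\[
 T=2^j,\quad \ell=U_{\max(j,j_0)},\quad w=(\log\ell)^2,\quad y_0=e^{\ell/(3w)},\quad h=h(u)=e^u/T .
\]
We consider only orders with $j\geq\ell^{1/30}$. A quantity is \emph{negligible} if it is $O_B(\exp(-\ell^B))$ for every $B$. The truncations in $\psi_j,\varphi_j,\kappa_j$ are negligible. Up to a negligible error, multiplication by a smooth cutoff widens a spectrum by at most $T/100$.

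Let $K(v)=T\exp(-c|Tv|^{1/2})\one_{|v|\leq3}$, with $c$ small and fixed. A \emph{bump} at $u$ is a function $f$ with $|f(v)|\ll K(v-u)$; we require $\ell/2\leq u\leq\ell^{28}$ and $h\geq1$. It measures the density of integers in an interval of length about $h$ near $e^u$. A \emph{packet} is a bump that differs negligibly, in $L^1$ and $L^\infty$, from a function with spectrum in $T\leq|t|\leq16T$.

For an integer $V\in[\ell-20,\ell-5]$ let $\omega$ be the completely multiplicative function with $\omega(p)=\chi(\log p-V)$, and put $\bn_V=\sum_n\omega(n)n^{-1}\delta_{\log n}$. Let $f$ be a bump at $u$. The terms of $\bn_V(f)$ with $\Omega(n)\leq w$ and $P^+(n)=p_i$ have sum $g_i=g_i(\log p_i)$, where
\[
 g_i(y)=\sum_{k\geq1}\ \sum_{\substack{P^+(m)<p_i\\\Omega(m)+k\leq w}}
 \frac{\omega(m)\chi(y-V)^k}{me^{ky}}\,f(\log m+ky),\qquad s_{i-1}<y<s_i .
\]
This vanishes unless $e^y\geq y_0$, and the integers $m$ in it are at most $e^{\ell w}$. By Lemma~\ref{lem:cluster} an interval of length $y_0^{-1/2}$ contains $O(w^2)$ of them. Together with \eqref{eq:mertens} this gives
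\begin{equation}\label{eq:increments}
 \sup|g_i|\ll w^3(h^{-1}+y_0^{-1/2}),\qquad \sum_i\E_{i-1}|g_i|\ll w .
\end{equation}
The terms $k\geq2$ contribute $O(\ell/y_0)$ to the last sum. Its part with $s_i\geq u-L$, where $1\leq L\leq\ell/4$, is $O(L/\ell)$. Put
\[
 W_f(t)=\sum_{s_i\leq t}(g_i-\E_{i-1}g_i),\qquad W_f=W_f(\infty).
\]
In probabilistic estimates we replace $g_i$ by zero whenever a stated bound for $\sup|g_i|$ fails. This preserves the martingale property and changes nothing on our event.

If $Y_i$ are martingale differences and $|\theta Y_i|\leq1$, then
\begin{equation}\label{eq:super}
 \mathcal X=\prod_i\exp\big(\theta Y_i-\theta^2\E_{i-1}Y_i^2\big)
\end{equation}
is a supermartingale. We use its consequence, Freedman's inequality \cite{Freedman}, in the following form. If $|Y_i|\leq B$ and $\sum\E_{i-1}Y_i^2\leq\sigma^2$, then all partial sums are $O(\sigma\sqrt{\ell w}+B\ell w)$ with probability at least $1-2e^{-\ell w}$. Thus
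\begin{align}
 W_f(t)&\ll w^3\sqrt{\ell/h}+w^4\ell/h+e^{-w},\label{eq:W}\\
 W_f(t')-W_f(t)&\ll w^2\sqrt{L/h}+w^4\ell/h\qquad(t'\geq t\geq u-L,\ h\leq\ell^4).\label{eq:Wtail}
\end{align}
With probability tending to $1$ as $j_0\to\infty$, these bounds hold for all $j$, $V$, $L$ and all the functions $f=K(\cdot-u)$ and $f=\psi_j(\cdot-u)$ with $u\in T^{-1}\mathbb Z$. We assume that they do. We denote the latter functions, the \emph{wavelets}, by $\psi_I$, and write $u_I,h_I,W_I$ accordingly.

Now let $j\geq1.8j_0$, and put
\[
 L_r=\ell w^{-r-6},\qquad t_r=\log T-2L_r,\qquad \tau_r=\tau_r(I)=w^8\sqrt{L_r/h_I}.
\]
A \emph{round} is an integer $r\geq1$ with $L_r\geq w^3$; there are at most $\log\ell$ rounds. The values $W_I(t_r)$ do not depend on $V$. We say that $I$ \emph{takes part} in round $r$ if
\begin{equation}\label{eq:part}
 \ell^2w^{28}/L_r\leq h_I\leq\ell^4 .
\end{equation}
It is \emph{exceptional} in round $r$ if, in addition, $|W_I(t_s)|>\tau_s$ for some $1\leq s\leq r$. We say that $I$ is \emph{near} $v$ if $|u_I-v|\leq\ell^4/T$.

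\begin{lemma}\label{lem:sparse}
There is an absolute constant $C_0$ such that the following holds, outside an event of probability $o(1)$ as $j_0\to\infty$, for every order $j\geq1.8j_0$, every round $r$ and every real $v$. Put $L=L_r$.

\textup{(a)} Only $O(\ell^{C_0})$ exceptional $I$ are near one of the points $v+\log(m/d)$ with $m,d\leq e^{Lw^2}$.

\textup{(b)} Consider the primes $p\in[e^{4L},\exp(\ell^{30})]$ for which an exceptional $I$ is near one of the points $v-\log p+\log(m/d)$ with $m,d\leq e^L$. The sum of $1/p$ over these primes is $O(\ell^{30}e^{-w^2})$.
\end{lemma}

\begin{proof}
Tripling the radius $\ell^4/T$, we may restrict $v$ to $e^{O(\ell)}$ multiples of $1/T$. Put $\Gamma(I,I')=\sum_i\E_{i-1}|g_i^Ig_i^{I'}|$, and call $I,I'$ \emph{related} if $\Gamma(I,I')>\ell^{-10}$. Let $k=\lceil\ell/L\rceil$. For $I_1,\ldots,I_k$ satisfying \eqref{eq:part}, any signs, and any $r_1,\ldots,r_k\leq r$, consider the martingale
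\[
 \sum_{l\leq k}\pm W_{I_l}(t_{r_l})/\tau_r(I_l).
\]
Since $h_I\tau_r\geq\ell w^{22}$, its increments are $O(k\ell^{-1}w^{-19})$. If the $I_l$ are pairwise unrelated, its total conditional variance is $O(kL^{-1}w^{-12})$ by \eqref{eq:increments}. Form $\mathcal X$ as in \eqref{eq:super} with $\theta=Lw^{10}$. If the $I_l$ are exceptional and pairwise unrelated, then for one of the $e^{O(\ell)}$ choices of signs and rounds the martingale exceeds $k$, and so
\begin{equation}\label{eq:large}
 \mathcal X\geq\exp(\ell w^9).
\end{equation}

(a) The candidates $I$ are determined by primes smaller than $y_0$, hence before the martingale starts. They form $\exp(O(\ell w^2))$ $k$-tuples. By \eqref{eq:large} we may assume that no $k$ exceptional candidates are pairwise unrelated. It remains to show that each candidate is related to at most $\ell^{O(1)}$ others.

For two candidates, $u_{I'}-u_I=\log(n_1/n_2)+O(\ell^4/T)$ with coprime $n_1,n_2\leq e^{2Lw^2}$. The definition of $g_i$ gives
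\[
 \Gamma(I,I')\ll\frac{\ell^2}{y_0}+\sum\frac1m,
\]
where the sum is over the pairs $m,m'\leq T\ell^5/y_0$ with $|\log(m'n_2/mn_1)|\leq\ell^5/T$. Pairs with $m'n_2=mn_1$ have $n_2\mid m$ and contribute $O(\ell/n_2)$. By Lemma~\ref{lem:pairs} the others contribute $O(\ell^Cn_1^2/y_0)=O(y_0^{-1/2})$. Thus related candidates have $n_2\ll\ell^{11}$ and $n_1\ll\ell^{15}$, as required.

(b) Fix a block $[P,eP]$ with $P\geq e^{4L}$, and divide $[\log P,\log P+1]$ into $T$ equal cells. The mass of a cell is its $\bp$-measure. Each cell has at most $e^{3L}$ candidates $I$, determined by the primes up to $e^L$. Call a cell bad if it has an exceptional candidate. We show that the bad cells have total mass less than $e^{-w^2}$.

Fix $I$ and a ratio $m/d$. Let $I'$ run over the wavelets satisfying \eqref{eq:part} with $u_{I'}=v-\log p+\log(m/d)+O(\ell^4/T)$. Then, for every $i$ and $y$,
\[
 \sum_{P\leq p\leq eP}\frac1p\sum_{I'}|g_i^{I'}(y)|\ll\ell^C\Big(\frac1P+\frac1{y_0}\Big).
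\]
Indeed, for each exponent of $e^y$ in $g_i^{I'}$, the product of $p$ and the cofactor lies, apart from a tail $O(e^{-\ell})$, in a fixed interval of length $O(P\ell^8/y_0)$. Now apply Lemma~\ref{lem:cluster}. Multiplying by $|g_i^I(y)|$, integrating and summing over $m,d$, we find that the cells with a candidate related to $I$ have total mass $O(\ell^Ce^{-2L})$. A single cell has mass $O(1/T+1/P)$.

Suppose that the bad cells have mass at least $e^{-w^2}$, and recall that $L\geq w^3$. Choosing cells one after another, we obtain a set of $k$-tuples of distinct cells, of product mass at least $(e^{-w^2}/2)^k=e^{-O(\ell)}$, each having pairwise unrelated exceptional candidates.

On the other hand, fix $k$ distinct cells, with masses $\pi_1,\ldots,\pi_k$, together with candidates, signs and rounds. Let $Z$ be the number of points $\log p$ in these cells and $A=T/P$. Then $\prod\pi_l\leq T^{-k}(1+A)^Z$. Each factor of \eqref{eq:super} is at most $e$, and the conditional probabilities that $\log p_i$ falls in one of the cells have sum $O(k/A)$. Therefore $\E\,\mathcal X(1+A)^Z\leq e^{O(k)}$. So the sum of $\mathcal X\prod\pi_l$ over all choices has expectation $e^{O(\ell)}$. By \eqref{eq:large}, the supposition has probability at most $\exp(-\ell w^8)$. Summing over $P$, $v$, $r$ and $j$ completes the proof.
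\end{proof}

We assume from now on that (a) and (b) hold.

\section{Construction of the correction}

If $I$ is exceptional in round $r$, put $a_{I,r}=W_I(t_r)-\sum_{s<r}a_{I,s}$. In all other cases put $a_{I,r}=0$. If $I$ takes part in round $r$, then $|W_I(t)|\leq\tau_0$ by \eqref{eq:W}, and $W_I$ changes by at most $\tau_r$ after time $t_r$ by \eqref{eq:Wtail}. Hence
\begin{equation}\label{eq:residual}
 |a_{I,r}|\leq2\tau_{r-1},\qquad
 W_I-\sum_ra_{I,r}\ll w^{23}\big(h_I^{-1/2}+\ell/h_I\big)
\end{equation}
whenever $j\geq1.8j_0$ and $1\leq h_I\leq\ell^4$. To see the second bound, let $r$ be the last round in which $I$ takes part. The left-hand side is then at most $2\tau_r$, and either $L_r<w^4$ or $h_IL_r<\ell^2w^{29}$. If there is no such round, then $h_I\leq\ell w^{35}$ and \eqref{eq:W} suffices.

Fix an order and a round $r$. Put $Q=\ell^{2C_0+20}$ and
\[
 \Mc=\{m:1<m\leq e^{L_r},\ P^-(m)>e^{w^2}\}.
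\]
For exceptional $I$ and $m\in\Mc$ define
\[
 \alpha_{I,m}(v)=\sum_{d\leq Q}\frac{\mu(d)}{dT}\,\psi_I(v+\log m-\log d).
\]
The \emph{centres} of $(I,m)$ are the points $u_I-\log m+\log d$, $d\leq Q$. We discard $(I,m)$ if one of its centres lies within $2\ell'^3/T'$ of a centre of a pair $(I',m')$ with $m'\ne m$, belonging to the same round and to an order $j'\leq j$. Here primed parameters refer to $j'$. Let $S_{I,r}$ be the sum of $1/m$ over the retained $m$, and put
\begin{equation}\label{eq:b}
 b=-\sum_{j,r}\ \sum_I\frac{a_{I,r}}{S_{I,r}}\sum_{m\text{ retained}}\alpha_{I,m},
\end{equation}
omitting any term with $S_{I,r}=0$. The part of order $j$ and round $r$ is supported in $[\log T-L_r-1,\ \log T-w^2/2]$. Since $t_r$ increases with $j$, this part is determined by the primes up to $e^{t_r}$. So $\lambda$ is an intensity.

Expand \eqref{eq:b} into translates of the $\psi_j$, replace each coefficient by its modulus and each $\psi_j$ by the corresponding $K$, and call the result $b^*$.

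\begin{lemma}\label{lem:b}
We have $b^*(v)\ll1/(v\log^4v)$ and
\begin{equation}\label{eq:primitive}
 \int_0^ue^v\,d(\varpi+b+\be)\ll1 .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $(I,m)$ is discarded because of $(I',m')$ and the centres given by $d,d'$. Then $j-j'\ll L_r$, and $I'$ is near $u_I+\log q$, where $q=m'd/(md')$. By Lemmas~\ref{lem:sparse}(a) and~\ref{lem:pairs} there are only $\ell^{O(1)}$ possible values of $q$ for a given $I$. Since $j'\leq j$, we have $q\leq2\ell^4$, and so $m'/m\leq2\ell^4Q$. All prime factors of $m'$ are larger than this, whence $m\nmid m'$. Thus $m$ shares a prime factor, necessarily larger than $e^{w^2}$, with the denominator of $q$. The discarded $m$ therefore have $\sum1/m\ll\ell^{O(1)}e^{-w^2}$. By \eqref{eq:mertens}, \eqref{eq:part} and \eqref{eq:residual},
\[
 S_{I,r}\gg L_r/w^2,\qquad |a_{I,r}|/S_{I,r}\ll w^{-7/2}/\ell .
\]

The terms of $b^*(v)$ whose centres are farther than $\ell^3/T$ from $v$ contribute $O(e^{-v})$. In a given round all the other terms have the same $m$, by the rule for discarding. They therefore belong to $O(\log\ell)$ orders. Summation over $d$, the orders and the rounds gives a factor $O(\log^3\ell)=O(w^{3/2})$. This proves the first assertion.

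Each translate of $\psi_j$, and each term of $\varpi$, has negligible integral against $e^v$. Thus only the terms whose support contains $u$ matter in \eqref{eq:primitive}. Those of $b$ have $T>e^u$ and contribute $O(b^*(u))+O(1)$. That of $\varpi$ contributes $O(1)$ by partial integration. For $\be$ use \eqref{eq:sampling}.
\end{proof}

For a given order $j$, let $b_{(j)}$ and $b^*_{(j)}$ be the parts of $b$ and $b^*$ of orders $j'$ with $|j'-j|\leq3$. Put
\[
 \Xi(u)=\sum_{\Omega(n)\leq2w}\frac1n\int b^*_{(j)}(y)\,K(y+\log n-u)\,dy .
\]

\begin{lemma}\label{lem:Xi}
For $u\leq\ell^{28}$ and $h\geq1$ we have $\Xi(u)\ll\ell^{C_0+3}h^{-1/2}+e^{-w^2/2}$.
\end{lemma}

\begin{proof}
Fix $j'$ and $r$, and put $L=L_r$. With an error $O(e^{-\ell})$ we may keep only the terms for which $I$ is near $u-\log q$, where $q=nd/m$. For these, $h\ell^{-4}\ll q\ll h$.

Let $h\leq e^{Lw^2/2}$. By Lemma~\ref{lem:sparse}(a) only $O(\ell^{C_0})$ wavelets $I$ occur, and by Lemma~\ref{lem:pairs} each determines $q$. Its contribution is
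\[
 \ll\frac{|a_{I,r}|}{S_{I,r}}\sum_{\substack{m\text{ retained}\\qm\in\Nc}}\frac{\#\{d\leq Q:d\mid qm\}}{qm}.
\]
If $q\in\Nc$, then $d\mid q$, and this is $O(2^{\Omega(q)}/q)=O(q^{-1/2})$. Otherwise the denominator of $q$ divides $m$ and so exceeds $e^{w^2}$. The contribution is then $O(\ell^{O(1)}e^{-w^2})$.

Let $h>e^{Lw^2/2}$. Then $n\geq e^{Lw^2/3}$, so $n=n_0p$ with $p\geq e^{4L}$. Use $b^*\ll1$, apply Lemma~\ref{lem:sparse}(b) with $v=u-\log n_0$, and sum over $n_0\leq e^u$.
\end{proof}

\begin{lemma}\label{lem:decomp}
Let $f$ be a bump at $u$. The terms of $\bn_V(f)$ with $\Omega(n)>w$ contribute $O(u/h+e^{-w})$. If $f$ is a packet and the system is regular up to $V$, then the other terms have sum
\[
 W_f+B_f+O(e^{-w}),\qquad\text{where }B_f\ll\Xi(u).
\]
If moreover $f=\psi_I$ with $j\geq1.8j_0$ and $h\leq Q/20$, then $B_f=-\sum_ra_{I,r}+O(e^{-w})$.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:cluster} with $\theta=1$ and $k=\lfloor w\rfloor$. Put $s(m)=s_i$ if $P^+(m)=p_i$, and $s(1)=v_0$. Then
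\[
 \sum_i\E_{i-1}g_i=\sum_{\Omega(m)\leq w-1}\frac{\omega(m)}m\int_{s(m)}^\infty\lambda(y)\chi(y-V)f(y+\log m)\,dy+O(\ell/y_0).
\]
Let $y_m=u-\log m$. The terms with $y_m<s(m)-T^{-1/2}$ are negligible. If $|y_m-s(m)|\leq T^{-1/2}$, write $m=m_0p$ with $p=P^+(m)$. Then $p\geq y_0$, and for given $m_0$ the value $\log p$ lies in an interval of length $O(T^{-1/2}+y_0^{-1/2})$. These terms contribute $O(\ell T^{-1/2}+\ell y_0^{-1/2})=O(e^{-w})$.

In the remaining terms the integral may be extended to $\mathbb R$. For $y\leq V$ only indices $J\leq j-5$ occur in $\lambda^\circ$, and only frequencies $\gamma_k\leq T/8$ occur in $\varpi$. Hence $\lambda^\circ$, $\varpi$ and $b-b_{(j)}$, multiplied by $\chi(y-V)$, are orthogonal to the packet up to negligible errors. On the support of $b_{(j)}$ we have $\chi(y-V)=1$. What is left is
\begin{equation}\label{eq:B}
 B_f=\sum_n\frac{\omega(n)}n\int b_{(j)}(y)f(y+\log n)\,dy\ll\Xi(u),
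\end{equation}
the sum being over $\Omega(n)\leq w-1$ and $y_n>s(n)+T^{-1/2}$.

In the last case of the lemma all relevant $n$ are at most $T^{1/10}$. So $\omega(n)=1$ and the condition on $y_n$ holds. By \eqref{eq:mertens} the condition on $\Omega(n)$ can be dropped with an error $O(e^{-w})$. The term of \eqref{eq:b} indexed by $(I',r,m)$ now contributes
\[
 -\frac{a_{I',r}}{S_{I',r}}\sum_{q:\,qm\in\Nc}\frac1{qm}\Big(\sum_{d\mid qm,\ d\leq Q'}\mu(d)\Big)\frac1{T'}\int\psi_{I'}(v-\log q)\,\psi_I(v)\,dv .
\]
As in the proof of Lemma~\ref{lem:Xi}, we may assume that $I'$ is near $u-\log q$ and that $q\in\Nc$. Then $q\leq9h\leq Q'$, so the sum over $d$ vanishes unless $q=1$. Summation over $m$ and orthonormality finish the proof.
\end{proof}

\begin{proposition}\label{prop:packet}
Let $j\geq\ell^{1/27}$ and $V=\lfloor\ell\rfloor-10$, and suppose that the system is regular up to $V$.

\textup{(a)} If $f$ is a packet at $u$, where $\ell-\sqrt\ell\leq u\leq\ell^{27}$ and $h\geq\ell$, then
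\[
 \bn_V(f)\ll w^{23}(h^{-1/2}+\ell/h)+\ell^{-4/3}.
\]
If also $h\geq e^{w^2}$, then $\bn_V(f)\ll e^{-w/2}$.

\textup{(b)} Let $f_v$ be deterministic packets at $v$, with $f_v=0$ for $v<\ell-7$ and $\|\partial_vf_v\|_\infty\ll T^2$. Put $z=e^{\ell/(4w)}$. Outside an event of probability $O(e^{-\ell})$,
\[
 \sum_{P^+(d)\leq z}\frac{\mu(d)}d\,\bn_V(f_{u-\log d})\ll e^{-w/2}\qquad\big(u\leq\ell^{27},\ h(u)\geq e^{w^2}\big).
\]
\end{proposition}

\begin{proof}
(a) Up to a negligible error, $f=\sum c_I\psi_I$ with $\sum|c_I|\ll1$, where the orders are within $3$ of $j$ and $|u_I-u|\leq4$. Apply Lemma~\ref{lem:decomp} to each wavelet, with the parameters of its own order. If $h_I\leq\ell^4$, the order is at least $1.8j_0$ by the definition of $H_J$, and we use \eqref{eq:residual}. If $h_I>\ell^4$, we use \eqref{eq:W}, together with Lemma~\ref{lem:Xi} when $h_I>Q/20$.

(b) It suffices to treat $u\in T^{-3}\mathbb Z$. Since $\bn_V(f_v)\ll\ell^C$ by Lemma~\ref{lem:cluster}, we may assume by \eqref{eq:mertens} that $\Omega(d)\leq w$.

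Consider first the integers $m$ in $\bn_V$ with $\Omega(m)>w$, and put $n=dm$. We have $d\leq h$, and $n$ has at most $\ell^{27}$ prime factors. With $\sigma=1-1/\log\ell$, the number of possible $d$ for a given $n$ is at most
\[
 \min\Big\{2^{\Omega(n)},\ h^\sigma\prod_{p\mid n}(1+p^{-\sigma})\Big\}\ll\min\{2^{\Omega(n)},\,h^\sigma\ell^C\}.
\]
Applying Lemma~\ref{lem:cluster} to each value $k>w$ of $\Omega(n)$, we bound these terms by $\ell^C(h^{\sigma-1}+2^{-w})\ll e^{-w/2}$.

To the other terms apply Lemma~\ref{lem:decomp}. Each product $dm$ now arises at most $4^w$ times. By \eqref{eq:B} and Lemma~\ref{lem:Xi} the terms $B_f$ contribute $O(4^w\Xi(u))=O(e^{-w})$. Since $z<y_0$, the terms $W_f$ combine into a martingale. Its increments are $O(4^w\ell^C(h^{-1}+y_0^{-1}))$ by Lemma~\ref{lem:cluster}, and their conditional absolute means have sum $O(\ell^2)$. Freedman's inequality bounds it by $O(e^{-w})$.
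\end{proof}

\section{Proof of the theorem}

Couple our system with that of Lemma~\ref{lem:free}, so that they coincide as long as their intensities do. With probability at least $9/10$ the supremum in Lemma~\ref{lem:free} is bounded by an absolute constant. For $j_0$ large we can therefore fix an outcome with algebraically independent primes for which this bound and all the estimates of Sections~3--5 hold. Proposition~\ref{prop:packet}(b) is required for one family in each order, namely \eqref{eq:fv} below.

\begin{lemma}\label{lem:error}
If the system is regular up to $u_0$, then $N_{\Pc}(x)-x\ll x^{2/3}$ for $x\leq e^{u_0}$. If it is regular everywhere, then \eqref{eq:main} holds.
\end{lemma}

\begin{proof}
Let $x=e^u$, and integrate \eqref{eq:identity} against $e^v$ over $[0,u]$. The first term on the right is the same for the two coupled systems, so it gives $O(\min(x,e^{U_{j_0}})^{2/3})$. The last three terms give $O(1)$ by \eqref{eq:primitive}.

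The term with index $J$ gives $\bc(\Phi-\varphi_J*\Phi)$, where $\Phi=e^v\chi_J\one_{v\leq u}$. If $u\geq U_{J+1}$, then $\Phi$ has no jump and this is negligible for the order $J$. There remain $O(1)$ indices $J$, all with $|u-U_J|\leq1$. For these and any order $j\geq J$, up to negligible errors, $\Phi-\varphi_j*\Phi$ is $h$ times a bump at $u$ and $\Delta_j*\Phi$ is $h$ times a packet at $u$. Taking $j=J$ and using Lemma~\ref{lem:cluster}, we obtain the bound $H_Ju^C\ll x^{1/2}$. This proves the first assertion.

For the second, let $u$ be large and let $j_1$ be the largest order with $h\geq2u$. Write
\[
 \Phi-\varphi_J*\Phi=\sum_{J\leq j<j_1}\Delta_j*\Phi+(\Phi-\varphi_{j_1}*\Phi).
\]
For these orders $\ell=u+O(\log u)$ and $h\ll\ell^2w^{70}$. Near $u$ the measures $\bc$ and $\bn_V$ differ by at most $\bp$, and $\bp(K(\cdot-u))\ll1/\ell$. By Proposition~\ref{prop:packet}(a) the sum contributes
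\[
 \ll\sum_j\big(w^{23}(h^{1/2}+\ell)+h/\ell\big)\ll u(\log u)^{140}.
\]
The last term contributes $O(\ell w^4)$ by \eqref{eq:increments}, \eqref{eq:W} and the first assertion of Lemma~\ref{lem:decomp}.
\end{proof}

We shall use the trivial bound for prime powers
\begin{equation}\label{eq:powers}
 \bq(K(\cdot-u))\ll u/h+e^{-u/3}.
\end{equation}
The next lemma is the classical proof of the prime number theorem, carried out in a finite range.

\begin{lemma}\label{lem:low}
Suppose that the system is regular up to a large number $u_0$. If $u_0\leq u\leq u_0+1$ and $j_*=\lceil u^{1/25}\rceil$, then $\varphi_{j_*}*\bc(u)=1-1/u+O(u^{-2})$.
\end{lemma}

\begin{proof}
Let $\bn'$ equal $\bn$ on $[0,u_0]$ and Lebesgue measure on $(u_0,\infty)$, and let $\Pi'$ be its convolution logarithm. The logarithmic series shows that $\bn-\bp-\bq=\bn'-\Pi'$ on $[0,u_0+v_0)$. By Lemma~\ref{lem:error}, $\varphi_{j_*}*\bn'(u)=1+O(u^{-2})$. In view of \eqref{eq:powers}, it remains to evaluate $\varphi_{j_*}*\Pi'(u)$.

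Put $Z(s)=\int e^{(1-s)v}d\bn'$. By Lemma~\ref{lem:error}, for $\sigma\geq1-u^{-2/5}$ and $|t|\leq2\cdot4^{j_*}$ the function $Z(s)-1/(s-1)$ and its derivative are $O(\log(|t|+2))$ and $O(\log^2(|t|+2))$. For $\sigma\geq1+u^{-2/5}$ we have $Z=\zeta_{\Pc}+O(e^{-\sqrt u})$ and $|\zeta_{\Pc}|\gg u^{-2/5}$. The inequality $\zeta_{\Pc}(\sigma)^3|\zeta_{\Pc}(\sigma+it)|^4|\zeta_{\Pc}(\sigma+2it)|\geq1$ gives $|Z|\gg u^{-31/100}$ for $\sigma=1+u^{-2/5}$ and $c\leq|t|\leq4^{j_*}$. Across the strip $|\sigma-1|\leq u^{-2/5}$ the function $Z$ then changes by only $O(u^{-32/100})$.

Hence $Z'/Z+1/(s-1)\ll u^{O(1)}$ for $\sigma\geq1-u^{-2/5}$ and $|t|\leq4^{j_*}$. Now $-Z'/Z$ is the transform of $v\,\Pi'$. Integrate this measure against $\varphi_{j_*}(u-v)/v$ by Laplace inversion, and move the part $|t|\leq4^{j_*}$ of the contour to $\sigma=1-u^{-2/5}$. The pole gives $1/u+O(u^{-2})$, and the rest is $O(e^{-\sqrt u})$.
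\end{proof}

\begin{proposition}\label{prop:regular}
The system is regular everywhere.
\end{proposition}

\begin{proof}
It is regular up to $U_{j_0}-1$. Suppose that it is regular up to $u_0\geq U_{j_0}-1$, and let $u_0\leq u\leq u_0+1$ and $\chi_J(u)\ne0$. By Lemmas~\ref{lem:b} and~\ref{lem:low}, regularity up to $u_0+1$ will follow from
\begin{equation}\label{eq:goal}
 \sum_{j_*\leq j<J}|\Delta_j*\bc(u)|\ll\frac1{u\log^8u}.
\end{equation}
Fix an order $j$ in this range and put $V=\lfloor\ell\rfloor-10$. Then $j\geq\ell^{1/26}$, $\ell-1\leq u\leq\ell^{26}$ and $e^\ell/T\gg\ell^2w^{70}$.

Let $\mu_V=\sum_d\mu(d)\omega(d)d^{-1}\delta_{\log d}$ and $\Pi_V$ be the convolution inverse and logarithm of $\bn_V$. Put $R=\mu_V*(\bn-\bn_V)$. This measure is supported in $[V-1,\infty)$, and $\bp+\bq-\Pi_V$ is the logarithm of $\delta_0+R$. Therefore, on $(V,\infty)$,
\begin{equation}\label{eq:expansion}
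 \bc=\bn_V+(\bq-\Pi_V)-(\mu_V-\delta_0)*(\bn-\bn_V)+\sum_{k\geq2}\frac{(-R)^{*k}}k,
\end{equation}
where $0\leq\bq-\Pi_V\leq\bq$. On $[0,u+2]$ the last two terms involve $\bn$ only on $[0,u_0-10]$.

We first compute $\kappa_j*(\bn-\bn_V)(v)$ for $v\leq u_0-1$. Put $\widetilde\chi=\chi(\cdot-\ell-7)$. Every composite $n\leq e^{\ell+8}$ has $\omega(n)=1$, so
\[
 \bn-\bn_V=\widetilde\chi\,(1-\chi(\cdot-V))\,\bp+(1-\widetilde\chi)\,\bn-(1-\widetilde\chi)\,\bn_V .
\]
Insert $\bp=\lambda^\circ+\varpi+b+\be$ in the first term and \eqref{eq:identity} in the second. By \eqref{eq:primitive}, $\varpi+b+\be$ contributes $O(1/h(v))$. The smooth terms are negligible. In the second term only indices $J'\geq j+7$ occur, and these are negligible because $\bc-\varphi_{J'}*\bc$ has no frequencies below $2^{J'}$. In the first term the indices with $U_{J'}\leq\ell-4$ satisfy $J'\leq j-5$ and are negligible as well. The other indices involve $\bc$ only on $[\ell-6,\ell+8]$, where $\bc=\bn_V$. Up to a negligible error we obtain
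\[
 \kappa_j*(\bn-\bn_V)(v)=\bn_V(f_v)+O\big(\one_{v\geq V-2}/h(v)\big),
\]
where
\begin{equation}\label{eq:fv}
 f_v=-(1-\widetilde\chi)\,\kappa_j(v-\cdot)-\sum_{U_{J'}>\ell-4}\varphi_{J'}*\big(\widetilde\chi\,\chi_{J'}\,\kappa_j(v-\cdot)\big).
\end{equation}
This family satisfies the hypotheses of Proposition~\ref{prop:packet}(b).

We next convolve with $\mu_V$. Factor each $d$ into its parts with prime factors at most $z$ and greater than $z$. By Proposition~\ref{prop:packet}(a), $\bn_V(f_v)\ll w^{-12}/\ell$. So the sum over the first parts is $O(w^{-10}/\ell)$ when $h(v)<e^{w^2}$, and by Proposition~\ref{prop:packet}(b) it is $O(e^{-w/2})$ otherwise. The second parts $d>1$, weighted by $\omega(d)/d$, have total mass $O(w)$. Their mass is $O(w^2/\ell)$ in each unit interval of $\log d$, as one sees by splitting off one prime factor. By \eqref{eq:mertens} their mass in $\log d>\ell w/2$ is $O(e^{-w/3})$. Also by \eqref{eq:mertens}, the error $O(1/h)$ contributes $O(T/e^\ell)$ for all $v$, and $O(e^{-w/3})$ for $v>\ell w$. Consequently $\kappa_j*R(v)\ll G(v)$ for $v\leq u_0-1$, where
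\[
 G(v)=\Big(\frac{\one_{h(v)<e^{w^2}}}{w^{10}\ell}+\frac{\one_{v\leq\ell w}}{w^6\ell^2}+e^{-w/3}\Big)\one_{V-2\leq v\leq u+1}.
\]
Removing the term $d=1$ by Proposition~\ref{prop:packet}(a), we get the same bound for $\kappa_j*(\mu_V-\delta_0)*(\bn-\bn_V)(v)$ for all $v\leq u+1$.

Only $k\leq\ell^{26}$ matters in \eqref{eq:expansion}, and $R$ has variation $O(\ell^C)$ on $[0,2u]$. Hence $\Delta_j*R^{*k}(u)$ differs negligibly from $\Delta_j*(\kappa_j*R)^{*k}(u)$. Since $\|G\|_1\ll w^{-5}/\ell$, we have $\sum_{k\geq2}(CG)^{*k}\ll w^{-15}\ell^{-2}$. At points $v>\ell w^2$ this sum is $O(e^{-w/3})$, because either $k>w$ or one of the $k$ variables exceeds $\ell w$. By \eqref{eq:expansion}, \eqref{eq:powers} and Proposition~\ref{prop:packet}(a),
\[
 \Delta_j*\bc(u)\ll\frac{\one_{h(u)<e^{2w^2}}}{w^{10}\ell}+\frac{\one_{u\leq2\ell w^2}}{w^6\ell^2}+e^{-w/3}+\frac u{h(u)}.
\]
It remains to sum over $j$. The first term occurs for $O(\log^4u)$ orders, all with $\ell\sim u$. In the second, $w\sim\log^2u$ and $\sum\ell^{-2}\ll(\log^4u)/u$. The third is smaller than any power of $1/u$. The fourth has sum $O(u/H_J)$. This proves \eqref{eq:goal}.
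\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:regular} and Lemma~\ref{lem:error} give \eqref{eq:main}. Only \eqref{eq:zeros} remains. Let $k$ be large, $\gamma=\gamma_k$ and $\Phi(v)=\xi(v-k)e^{-i\gamma v}$. Integrate $\Phi$ against \eqref{eq:identity}. For the indices $J$ that occur we have $\gamma=o(2^J)$, so only $\varpi$ and $\be$ are not negligible. By \eqref{eq:sampling}, $|\be(\Phi)|\leq2k^{-3}$, while $\int\Phi\varpi\sim4k^{-3}\int\xi^2$ and $\int\xi^2\geq1$. Thus
\begin{equation}\label{eq:lower}
 k^{-3}\leq|\bn(\Phi)|=\Big|\frac1{2\pi i}\int_{(1)}\zeta_{\Pc}(1+i\gamma+s)\,e^{ks}\Big(\int\xi(v)e^{sv}dv\Big)ds\Big| .
\end{equation}

Put $\eta=D_0(\log k)/k$, and suppose that $\zeta_{\Pc}$ has no zero with $\sigma\geq1-\eta$ and $\gamma/2\leq t\leq2\gamma$. Let $s_0=1+\eta+it$ with $|t-\gamma|\leq\gamma/4$. Then $\log\zeta_{\Pc}\ll\log k$ for $|s-s_0|\leq\eta/2$, and by \eqref{eq:main} $\log|\zeta_{\Pc}|\leq CD_0\log k$ for $|s-s_0|\leq2\eta$. The Borel--Carath\'eodory theorem gives $\log\zeta_{\Pc}\ll D_0\log k$ for $|s-s_0|\leq7\eta/4$. By the three circles theorem, $\log\zeta_{\Pc}\ll D_0^{\alpha}\log k$ for $|s-s_0|\leq3\eta/2$, where $\alpha=\log3/\log(7/2)<1$.

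Move the contour in \eqref{eq:lower} to $\Re s=-\eta/2$. The pole and the range $|\Im s|>\gamma/4$ are negligible, so the right-hand side is $O(k^{CD_0^\alpha-D_0/2})$. For a large constant $D_0$ this is a contradiction. Hence there is a zero in the stated region for every large $k$, and \eqref{eq:zeros} follows.
\end{proof}

\section{A conjecture on the threshold}

We have not tried to reduce the exponent $140$. The factor $\log x$ in \eqref{eq:main}, however, seems to be the limit of any construction of this kind. Composite numbers without arithmetic structure should fluctuate by about $\sqrt h$ in intervals of length $h$. Such an interval contains only about $h/\log x$ primes, which cannot compensate until $\sqrt h$ is of order $\log x$. This is only a heuristic, but together with Theorem~\ref{thm:main} it suggests that Beurling identified the correct order of magnitude, although his conclusion has to be weakened to admit the examples of \cite{Pavlenkov}.

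\begin{conjecture}
If \eqref{eq:conj} holds, then every element of $\Pc$ is of the form $r^{1/k}$ with $r$ an ordinary prime and $k\geq1$ an integer. On the other hand, Theorem~\ref{thm:main} remains true with the error term $O(\log x)$.
\end{conjecture}

Neither statement is proved here.

\end{document}
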